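\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ol}{\overline}

\title{An Optimal Sensitivity Oracle for All-Pairs Mincuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=(V,E)$ be an undirected multigraph on $n$ vertices. A sensitivity oracle for all-pairs mincuts receives two vertices $s,t$ and one failed or inserted edge, and reports the $(s,t)$-mincut of the modified graph. The best known oracles report its value in $\cO(1)$ time using $\cO(n^2)$ space (Baswana and Pandey), or in $\cO(n)$ time using $\cO(n)$ space (Bhanja, Parter, and Petruschka). We show that no trade-off is needed.
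\begin{enumerate}
\item There is an oracle of $\cO(n)$ words that reports the new value in $\cO(1)$ worst-case time, and a new mincut in $\cO(n)$ time. All three bounds are optimal. Linear space with constant query time was not known even for a single source and insertions only.
\item For any four vertices $s,t,x,y$ of a weighted graph, the same structure decides in $\cO(1)$ time whether some $(s,t)$-mincut separates $x$ from $y$, and whether $x$ lies in the nearest mincut from $s$ to $t$.
\item The oracle can be distributed into labels of $\cO(\log n)$ words per vertex, so that the labels of $s,t,x,y$ determine the new value. This label size is optimal.
\end{enumerate}
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected undirected multigraph with $n$ vertices and $m$ edges. For $s,t\in V$, let $c_{s,t}$ be the least number of edges whose removal separates $s$ from $t$. The Gomory--Hu tree \cite{GH61} stores all these values, and one mincut for each pair, in $\cO(n)$ space. It returns a value in $\cO(1)$ time and a cut in $\cO(n)$ time. We ask whether the same bounds hold when the query may also change one edge of the graph. Following \cite{BP22}, a \emph{sensitivity oracle for all-pairs mincuts} supports two queries.
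\begin{itemize}
\item \textsc{ft-Mincut}$(s,t,x,y)$: given that $(x,y)\in E$, find the $(s,t)$-mincut when one copy of this edge is removed.
\item \textsc{in-Mincut}$(s,t,x,y)$: find the $(s,t)$-mincut when an edge $(x,y)$ is added.
\end{itemize}
The answers depend on all $(s,t)$-mincuts of $G$. We view an $(s,t)$-mincut as a vertex set containing $s$. The intersection of all of them is the \emph{nearest mincut} from $s$ to $t$, denoted by $s^N_t$. Since cut values are integers, we have the following.

\begin{fact}[\cite{PQ80}]\label{fact:basic}
The failure of $(x,y)$ lowers $c_{s,t}$ by one if some $(s,t)$-mincut separates $x$ from $y$. The insertion of $(x,y)$ raises $c_{s,t}$ by one if one of $x,y$ lies in $s^N_t$ and the other in $t^N_s$. In all other cases the value is unchanged.
\end{fact}

\paragraph{Previous Results:}
Baswana, Gupta, and Knollmann \cite{BGK22} handled insertions with $\cO(n^2)$ space and $\cO(1)$ query time. Baswana and Pandey \cite{BP22} obtained these bounds for failures as well. They also gave an $\cO(m)$ space oracle with slower queries, and asked for a trade-off between the two.

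Three recent papers reduced the space to $\cO(n)$, each with $\cO(n)$ query time. Bhanja, Parter, and Petruschka \cite{BPP26a} did so for failures with a fixed source. Bhanja, Kenneth-Mordoch, and Petruschka \cite{BKP26} did so for insertions and all pairs, and left faster queries as an open problem. Bhanja, Parter, and Petruschka \cite{BPP26b} then covered failures for all pairs. Their structure spends $\cO(n)$ time on each new pair $s,t$, after which it tests any edge in constant time. The only subquadratic oracle with polylogarithmic query time that we know of needs a fixed source and $\cO(n^{3/2})$ space \cite{BPP26a}.

\begin{center}\small
\begin{tabular}{lllll}
\hline
 & Pairs & Update & Space & Time for the value\\
\hline
\cite{BP22} & all & both & $\cO(n^2)$ & $\cO(1)$\\
\cite{BP22} & all & both & $\cO(m)$ & $\cO(\min(m,nc_{s,t}))$\\
\cite{BPP26a} & fixed source & failure / insertion & $\cO(n^{3/2})$ & $\cO(\log n)$ / $\cO(1)$\\
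\cite{BKP26} & all & insertion & $\cO(n)$ & $\cO(n)$\\
\cite{BPP26b} & all & both & $\cO(n)$ & $\cO(n)$\\
This paper & all & both & $\cO(n)$ & $\cO(1)$\\
\hline
\end{tabular}
\end{center}

\paragraph{Our Contribution:}
We use the word RAM, where a word holds a vertex name or a cut value. Our structures are deterministic, can be built in polynomial time, and do not access $G$ during a query.
\begin{enumerate}
\item {\bf Space and Query Optimal:} We give an $\cO(n)$ space oracle that reports the new value in $\cO(1)$ time and a new mincut in $\cO(n)$ time (Theorem~\ref{thm:main}). The constant query time is the new part. Reporting the cut within these bounds is due to \cite{BPP26b}, and we include a different, short proof of it.
\item {\bf Mincut Queries:} In weighted graphs, $\cO(n)$ space suffices to decide in $\cO(1)$ time whether some $(s,t)$-mincut separates two given vertices, and whether $x\in s^N_t$ (Theorem~\ref{thm:queries}). For a fixed source, the second query amounts to reachability in the farthest mincut DAG of \cite{BGK22}. It was asked in \cite{BPP26a} whether their $\cO(n^{3/2})$ space bound for that task can be improved.
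\item {\bf Distributed:} Labels of $\cO(\log n)$ words at $s,t,x,y$ determine the new value (Theorem~\ref{thm:labels}). The distributed oracle of \cite{BP22} reads data only at $x$ and $y$, but keeps $\cO(n)$ words at each vertex.
\end{enumerate}

\paragraph{Related Work:}
Picard and Queyranne \cite{PQ80} represented all mincuts of one pair by a DAG. Gusfield and Naor \cite{GN93} recovered the DAG of any pair from DAGs stored on the edges of a Gomory--Hu tree, using $\cO(mn)$ space. The oracles of \cite{BP22,BPP26a,BKP26,BPP26b} rest on the connectivity carcass of Dinitz and Vainshtein \cite{DV94,DV00}. We borrow several notions from the carcass, as indicated below, but our proofs do not need its theory. Linear space is impossible for two updates, which require $\Omega(n^2)$ bits even for one pair \cite{Bha25}.

\paragraph{Overview of our results:}
The $(s,t)$-mincuts divide $V$ into \emph{units}, the maximal sets that none of them splits. Both queries ask whether given vertices share a unit. The linear-space structures of \cite{BKP26,BPP26b} rebuild the units of the query pair level by level. We instead store the units of all pairs together, in three steps.

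First, we choose non-crossing mincuts greedily, lightest first, until no more can be added. The resulting tree shows that every unit of every pair is described by one of two families. It is either the intersection of at most two members of a family $\cN$, which the tree locates, or a member of a family $\cU$.

Second, we study how these sets meet. A non-terminal unit of \emph{any} pair is never split by an $(s,t)$-mincut unless it contains $s$ or $t$. So any member of $\cU$ that contains $x,y$ and avoids $s,t$ certifies that $x,y$ share a unit, and we need not know which pair it came from. We also show that members of $\cN$, and members of $\cU$, can cross only in a restricted way. We call such families \emph{guarded}.

Third, we show that every guarded family is described by four laminar families. A query then takes a constant number of interval tests and lowest common ancestor (LCA) queries.

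\paragraph{Organization of the paper:}
Section~\ref{sec:prelim} collects basic facts. Sections~\ref{sec:tree}, \ref{sec:insights} and \ref{sec:guarded} carry out the three steps. Section~\ref{sec:oracle} assembles the oracle and Section~\ref{sec:labels} distributes it. The appendices cover reporting a cut, preprocessing, and the space lower bound.

\section{Preliminaries}\label{sec:prelim}

Except in statements about failures and insertions, $G$ may have arbitrary positive edge weights. For disjoint $A,B\subseteq V$, let $c(A,B)$ be the total weight of the edges between them. Put $\ol A=V\setminus A$ and $c(A)=c(A,\ol A)$. A \emph{cut} is a pair $\{A,\ol A\}$ of nonempty sets, called its \emph{sides}.

A set $X$ \emph{splits} $U$ if $U\cap X$ and $U\setminus X$ are both nonempty. Two sets $A,B$ \emph{overlap} if $A\cap B$, $A\setminus B$ and $B\setminus A$ are nonempty. They \emph{cross} if in addition $A\cup B\ne V$. Crossing is unaffected by complementing a set, so it is also defined for cuts. A family with no overlapping pair is \emph{laminar}.

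An \emph{$(s,t)$-mincut} is a set $X$ with $s\in X$, $t\notin X$ and $c(X)=c_{s,t}$. A \emph{pairwise mincut} is an $(s,t)$-mincut for some $s,t$. For $|S|\ge2$, an \emph{$S$-mincut} is a set that splits $S$ and has the least possible value $c_S$. The \emph{trace} of $X$ on $S$ is $X\cap S$.

\subsection{Uncrossing mincuts}
Counting edges gives
\begin{align}
c(A)+c(B)&=c(A\cap B)+c(A\cup B)+2c(A\setminus B,B\setminus A),\label{eq:sub}\\
c(A)+c(B)&=c(A\setminus B)+c(B\setminus A)+2c(A\cap B,\ol{A\cup B}).\label{eq:posi}
\end{align}
Let $A$ be an $S$-mincut and $B$ an $S'$-mincut. If one of $A\cap B$, $A\cup B$ splits $S$ and the other splits $S'$, then by \eqref{eq:sub} they are an $S$-mincut and an $S'$-mincut respectively, and the last term is zero. The same holds for $A\setminus B$ and $B\setminus A$ by \eqref{eq:posi}. We call this \emph{uncrossing}. The following special case goes back to Gomory and Hu.

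\begin{lemma}[\cite{GH61}]\label{lem:GH}
Let $X$ be an $(s,t)$-mincut and $D$ a $(b,a)$-mincut, with $s\notin D$ and $b\notin X$. Then $X\setminus D$ is an $(s,t)$-mincut, $D\setminus X$ is a $(b,a)$-mincut, and no edge joins $X\cap D$ to $\ol{X\cup D}$.
\end{lemma}

Suppose a $(b,a)$-mincut $D$ avoids both $s$ and $t$. To \emph{round} an $(s,t)$-mincut $X$ at $(D,b)$ is to replace it by $X\cup D$ if $b\in X$, and by $X\setminus D$ otherwise. By Lemma~\ref{lem:GH}, applied to $\ol X$ or to $X$, the result is an $(s,t)$-mincut.

The next lemma is also known; see \cite{DV00,BGK22,BPP26b}.

\begin{lemma}\label{lem:three}
For $i=1,2,3$, let $X_i$ be an $(a_i,b_i)$-mincut, and suppose $a_i\notin X_j$ whenever $i\neq j$. Then $X_1\cap X_2\cap X_3=\emptyset$.
\end{lemma}
\begin{proof}
Let $Y_0=X_1\cap X_2\cap X_3$, and let $Y_i$ consist of the vertices in $X_i$ and in neither of the other two sets. An edge between two of $Y_0,\dots,Y_3$ leaves two of the sets $X_i$. An edge with exactly one end in $Y_0\cup\dots\cup Y_3$ leaves at least one. Hence $\sum_{i=0}^3c(Y_i)\le\sum_{i=1}^3c(X_i)$. For $i\ge1$, the set $Y_i$ separates $a_i$ from $b_i$, so $c(Y_i)\ge c(X_i)$. Thus $c(Y_0)=0$, and $Y_0$ is empty because $G$ is connected.
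\end{proof}

\subsection{Units of a pair}
The \emph{units} of $(s,t)$ are the equivalence classes of the relation ``no $(s,t)$-mincut separates $x$ from $y$''. They are the nodes of the strip of \cite{DV00}. The units $s^N_t$ and $t^N_s$ are \emph{terminal} and the others are \emph{non-terminal}.

The $(s,t)$-mincuts are closed under union and intersection. In a maximal chain of them, the difference of two consecutive members $A\subset A'$ is a unit. Indeed, if a mincut $X$ split it, then $(X\cup A)\cap A'$ would extend the chain. So for every non-terminal unit $U$ there is a partition $V=A\cup U\cup B$ in which $A$ is an $(s,t)$-mincut and $B$ is a $(t,s)$-mincut. We say that $A,B$ \emph{flank} $U$.

\subsection{Connectivity classes}
The \emph{class} of a pair $s\neq t$ is $S_{s,t}=\{s\}\cup\{v\ne s: c_{s,v}\ge c_{s,t}\}$. These are the Steiner sets of the hierarchy tree of \cite{KKKP04}. The inequality $c_{u,w}\ge\min(c_{u,v},c_{v,w})$ gives the following standard properties. The classes form a laminar family. If $S=S_{s,t}$, then $c_S=c_{s,t}$, and $c_{a,b}<c_S$ for all $a\in S$ and $b\notin S$. If $S'\subsetneq S$ are classes, then $c_{S'}>c_S$. A version of the next lemma appears in \cite{BKP26}.

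\begin{lemma}\label{lem:class}
Let $S,S'$ be classes. If an $S$-mincut $X$ splits $S'$, then $S\subseteq S'$.
\end{lemma}
\begin{proof}
We have $c_{S'}\le c(X)=c_S$, which rules out $S'\subsetneq S$. Suppose $S\cap S'=\emptyset$. Let $C$ be an $(a,b)$-mincut with $a\in S$ and $b\in S'$. Then $c(C)<\min(c_S,c_{S'})$, so $C$ contains $S$ and avoids $S'$. Now $X\cap C$ splits $S$ and $X\cup C$ splits $S'$. So \eqref{eq:sub} gives $c_S+c_{S'}\le c_S+c(C)$, a contradiction.
\end{proof}

In particular, each pairwise mincut $X$ is an $S$-mincut for exactly one class $S$. We call it the class of $X$ and denote it by $S(X)$.

\section{A Compact Tree for Locating Units}\label{sec:tree}

\subsection{Construction of the tree}
Scan the cuts given by pairwise mincuts in nondecreasing order of value. \emph{Choose} a cut if it crosses no cut chosen before it. The chosen cuts do not cross, and they satisfy the following.
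\begin{equation}\label{eq:max}
\text{A pairwise mincut $X$ that crosses no chosen cut of value at most $c(X)$ is chosen.}\tag{$*$}
\end{equation}
A family of non-crossing cuts is represented by a tree $T$ and a map from $V$ to its nodes \cite{EG77}. The edges of $T$ correspond bijectively to the cuts: deleting an edge divides $V$ into the two sides of its cut. We give each edge the value and the class of its cut. A \emph{side of $T$} is a side of a chosen cut.

A node to which no vertex is mapped is \emph{empty}. Empty nodes have degree at least three, since the cuts are distinct and have nonempty sides. Hence $T$ has $\cO(n)$ nodes. A \emph{triangle} is an empty node of degree three whose edges all have the same class.

For the rest of this section, fix $s\ne t$ and put $\lambda=c_{s,t}$ and $S=S_{s,t}$. Consider the sides of $T$ that avoid $s,t$ and have value at most $\lambda$, and call the maximal ones \emph{branches}. Branches do not cross and all avoid $s$, so they are pairwise disjoint. We can therefore round an $(s,t)$-mincut at all branches, one after another. The result crosses no chosen cut of value at most $\lambda$ that keeps $s$ and $t$ together.

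\begin{lemma}\label{lem:contains}
Some side of $T$ is an $(s,t)$-mincut.
\end{lemma}
\begin{proof}
Otherwise every chosen cut of value at most $\lambda$ keeps $s,t$ together. Round any $(s,t)$-mincut at all branches. The result is chosen by \eqref{eq:max}, a contradiction.
\end{proof}

Thus each node holds at most one vertex, and we identify a vertex with its node.

\subsection{Blocks and their cores}
By Lemma~\ref{lem:contains}, the lightest edges on the path from $s$ to $t$ in $T$ have value $\lambda$. Let them be $e_1,\dots,e_k$ in order, and let $C_1\subset\dots\subset C_k$ be their sides containing $s$. Put $C_0=\emptyset$ and $C_{k+1}=V$. The \emph{blocks} of $(s,t)$ are the sets $B_i=C_{i+1}\setminus C_i$ for $0\le i\le k$. Each unit lies in one block, and so does each side of $T$ avoiding $s,t$.

The block $B_i$ is \emph{triangular at $z$} if $e_i$ and $e_{i+1}$ meet at a triangle $z$. In that case $B_i$ is a side of the third edge at $z$, so it is an $S$-mincut. Note that $B_i$ is triangular exactly when $i\ge1$ and the end of $e_i$ towards $t$ is a triangle.

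\begin{lemma}\label{lem:block}
If $B_i$ is not triangular, then no $(s,t)$-mincut splits $B_i\cap S$.
\end{lemma}
\begin{proof}
Suppose an $(s,t)$-mincut $X$ contains $u$ but not $v$, where $u,v\in B_i\cap S$. Replacing $X$ by $(X\cup C_i)\cap C_{i+1}$, assume $C_i\subseteq X\subseteq C_{i+1}$. Rounding at all branches preserves these inclusions. The result then crosses no chosen cut of value at most $\lambda$. By \eqref{eq:max}, it equals $C_i$ or $C_{i+1}$.

A branch $D$ that contains a vertex $w\in S$ is a $(w,s)$-mincut, since $c(D)\le\lambda\le c_{w,s}$. So we may round at $(D,w)$. If no branch contains both $u$ and $v$, we can thus round without moving either of them. This is impossible, since neither $C_i$ nor $C_{i+1}$ separates them.

Hence one branch $D$ contains both, and $D$ is an $S$-mincut. Round at all other branches, and then at either $(D,u)$ or $(D,v)$. The two results differ exactly in $D$, so they are $C_{i+1}$ and $C_i$. Therefore $1\le i<k$, and the sides $C_i$, $D$, $\ol{C_{i+1}}$ partition $V$. The part of $T$ between their three edges consists of empty nodes, each of degree at least three. So it is a single node, and this node is a triangle.
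\end{proof}

For a side $D$ of $T$, the $S(D)$-mincuts having the same trace on $S(D)$ as $D$ are closed under intersection. Let $N(D)$ be the smallest of them. (In the carcass, this is the tight cut of the bunch of $D$.) Define
\[
\cN=\{N(D): D\text{ is a side of }T\}.
\]
With the convention $N(V)=V$, the \emph{core} of $B_i$ is $W_i=N(C_{i+1})\cap N(\ol{C_i})$. Clearly $B_i\cap S\subseteq W_i\subseteq B_i$.

\begin{definition}
A non-terminal unit of $(s,t)$ is \emph{stretched} if it avoids $S_{s,t}$. It is a \emph{bead} if it is itself an $S_{s,t}$-mincut. Let $\cU$ be the family of all stretched units and beads of all pairs.
\end{definition}

\begin{lemma}\label{lem:types}
The following hold for each block $B_i$.
\begin{enumerate}
\item If $B_i$ is not triangular, then no $(s,t)$-mincut splits $W_i$, and every unit in $B_i$ is stretched or equals $W_i$. In particular, $s^N_t=N(C_1)$.
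\item If $B_i$ is triangular, then every unit in $B_i$ is stretched or is a bead.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $X$ be an $(s,t)$-mincut. As before, we can make $C_i\subseteq X\subseteq C_{i+1}$ without changing $X\cap B_i$. If $B_i\cap S\subseteq X$, then $i<k$ and $X$ has the trace of $C_{i+1}$ on $S$. So $W_i\subseteq N(C_{i+1})\subseteq X$. Otherwise $X$ avoids $B_i\cap S$ by Lemma~\ref{lem:block}, and in the same way $W_i\subseteq N(\ol{C_i})\subseteq\ol X$. Thus $W_i$ is never split.

Each of the two sets defining $W_i$ is $V$, an $(s,t)$-mincut or a $(t,s)$-mincut. So $W_i$ is a unit if it is nonempty. A unit in $B_i$ that meets $S$ meets $W_i$, and hence equals it. The block $B_0$ is not triangular, so $s^N_t=W_0=N(C_1)$.

(2) A unit $U\subseteq B_i$ is non-terminal. Suppose it contains some $b\in S$, and let $A,B$ flank it. The $S$-mincut $B_i$ is a $(b,s)$-mincut avoiding $s$ and $t$. By Lemma~\ref{lem:GH}, $B_i\setminus A$ is a $(b,s)$-mincut. By the same lemma, so is $(B_i\setminus A)\setminus B=U$. Hence $U$ is a bead.
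\end{proof}

\section{Insights into Crossing Units}\label{sec:insights}

Dinitz and Vainshtein \cite{DV94} showed that, for one Steiner set, a stretched unit is the same in all strips in which it appears. The next lemma is a counterpart for two unrelated pairs, whose mincut values may differ.

\begin{lemma}[Intactness Lemma]\label{lem:intact}
Let $U$ be a non-terminal unit of a pair $(a,b)$. If $s,t\notin U$, then no $(s,t)$-mincut splits $U$.
\end{lemma}
\begin{proof}
Let $A\ni a$ and $B\ni b$ flank $U$, and suppose an $(s,t)$-mincut $X$ splits $U$. If $s\in A$ and $b\notin X$, then by Lemma~\ref{lem:GH} the set $(B\cup U)\setminus X$ is a $(b,a)$-mincut. It splits $U$, which is impossible. Exchanging $a$ with $b$, and $(s,X)$ with $(t,\ol X)$, we obtain
\[
s\in A\Rightarrow b\in X,\qquad s\in B\Rightarrow a\in X,\qquad
t\in A\Rightarrow b\notin X,\qquad t\in B\Rightarrow a\notin X.
\]
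So one of $s,t$ lies in $A$ and the other in $B$, and $X$ separates $a$ from $b$. But then $c(X)=c_{s,t}\le c(A)=c_{a,b}$. Hence $X$ or $\ol X$ is an $(a,b)$-mincut that splits $U$, a contradiction.
\end{proof}

We now isolate the property that $\cN$ and $\cU$ share.

\begin{definition}[Guarded family]
A family $\cA$ of subsets of $V$ is \emph{guarded} if the following hold.
\begin{itemize}
\item[(G1)] Each $A\in\cA$ has a vertex, its \emph{guard}, that lies in every member crossing $A$.
\item[(G2)] The union of any three pairwise crossing members is $V$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:N}
The family $\cN$ is guarded.
\end{lemma}
\begin{proof}
Let $N=N(D)$ and $N'=N(D')$ cross. Let $S,S'$ be their classes, and put $Q=D\cap S$ and $Q'=D'\cap S'$. We claim that
\begin{equation}\label{eq:guard}
S\setminus Q\subseteq N'\quad\text{and}\quad S'\setminus Q'\subseteq N.
\end{equation}

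Suppose first that $S=S'$. As $D,D'$ do not cross, $Q$ and $Q'$ are nested, are disjoint, or cover $S$. If $Q\subseteq Q'$, uncrossing shows that $N\cap N'$ is an $S$-mincut with trace $Q$, so $N\subseteq N'$. The case $Q'\subseteq Q$ is symmetric. If $Q\cap Q'=\emptyset$, then $N\setminus N'$ is an $S$-mincut with trace $Q$, so $N\cap N'=\emptyset$. These outcomes contradict crossing. Hence $Q\cup Q'=S$, which gives \eqref{eq:guard}.

Now let $S\ne S'$, and assume by symmetry that $S\not\subseteq S'$. By Lemma~\ref{lem:class}, $N$ does not split $S'$. Each of the following cases contradicts crossing.
\begin{itemize}
\item $S'\cap N=\emptyset$ and $Q\not\subseteq N'$. Then $N\setminus N'$ splits $S$, and $N'\setminus N$ has trace $Q'$ on $S'$. Uncrossing and the minimality of $N'$ give $N\cap N'=\emptyset$.
\item $S'\cap N=\emptyset$ and $Q\subseteq N'$. Then $N\cup N'$ splits $S'$, and $N\cap N'$ has trace $Q$ on $S$. This gives $N\subseteq N'$.
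\item $S'\subseteq N$ and $S\setminus Q\not\subseteq N'$. Then $N\cup N'$ splits $S$, and $N\cap N'$ has trace $Q'$ on $S'$. This gives $N'\subseteq N$.
\end{itemize}
In the remaining case $S'\subseteq N$ and $S\setminus Q\subseteq N'$, so \eqref{eq:guard} holds.

By \eqref{eq:guard}, any $g\in S\setminus Q$ is a guard of $N$. Moreover, $\ol N$ is a $(g,q)$-mincut for any $q\in Q$. So the complements of three pairwise crossing members satisfy the hypothesis of Lemma~\ref{lem:three}, and (G2) follows.
\end{proof}

\begin{lemma}\label{lem:U}
The family $\cU$ is guarded.
\end{lemma}
\begin{proof}
For each member of $\cU$, fix a pair of which it is a stretched unit or a bead. Let $U,U'\in\cU$ cross. Let their pairs be $(s,t)$ and $(s',t')$, with classes $S$ and $S'$. We claim that
\begin{equation}\label{eq:both}
s,t\in U'\quad\text{and}\quad s',t'\in U.
\end{equation}
The set $U'$ meets $U$ and is not contained in it, so some $(s,t)$-mincut splits $U'$. By Lemma~\ref{lem:intact}, $U'$ contains $s$ or $t$. Rename them so that $s\in U'$. Likewise we may assume $s'\in U$.

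Suppose both units are stretched. Then $s\notin S'$ and $s'\notin S$, so the two classes are disjoint. By Lemma~\ref{lem:class}, no $(s,t)$-mincut splits $S'$. Thus $S'\subseteq U$, and symmetrically $S\subseteq U'$.

Otherwise we may assume that $U$ is a bead, and that $c_S\le c_{S'}$ if both are beads. Suppose $t'\notin U$. Then the $S$-mincut $U$ splits $S'$, so $S\subseteq S'$ by Lemma~\ref{lem:class}. Now $s\in U'\cap S'$, so $U'$ is a bead and $c(U)\le c_{S'}$. This makes $U$ an $(s',t')$-mincut that splits $U'$, which is impossible. Hence $s',t'\in U$.

Suppose next that $t\notin U'$. Then there is an $(s',t')$-mincut or a $(t',s')$-mincut $Y$ with $U'\subseteq Y$ and $t\notin Y$. The set $\ol U$ avoids $s',t'$ and is a $(t,b)$-mincut for any $b\in U\cap S$. By Lemma~\ref{lem:GH}, $Y\setminus\ol U=Y\cap U$ is a mincut between $s'$ and $t'$. It splits $U'$, which is again impossible. This proves \eqref{eq:both}.

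So $s$ is a guard of $U$. For (G2), suppose that a vertex $v$ lies outside three pairwise crossing members $U_1,U_2,U_3$. Of two sets flanking $U_i$, let $X_i$ be the one containing $v$. It is an $(a_i,b_i)$-mincut, where $\{a_i,b_i\}$ is the pair of $U_i$. For $j\ne i$ we have $a_i\in U_j$ by \eqref{eq:both}, and hence $a_i\notin X_j$. Since $v\in X_1\cap X_2\cap X_3$, this contradicts Lemma~\ref{lem:three}.
\end{proof}

\section{Compact Representation for Guarded Families}\label{sec:guarded}

This section concerns set families only. Let $\cA$ be guarded and fix a vertex $r$. We treat the members that avoid $r$ and those that contain $r$ separately.

\begin{lemma}\label{lem:two}
The members of $\cA$ that avoid $r$ can be partitioned into two laminar families.
\end{lemma}
\begin{proof}
Two such members overlap if and only if they cross. Join overlapping members by an edge. We show that this graph is bipartite. By (G2) it has no cycle of length three. Any two neighbours of a member $A$ contain its guard and do not overlap, so they are nested.

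Suppose there is an odd cycle, and take a shortest one. It has length at least five. Let $A$ be a member of least cardinality on it, and let $B\subset B'$ be its neighbours on the cycle. Let $C$ be the other neighbour of $B$ on the cycle. The sets $A$ and $C$ are nested, so $A\subset C$. Then
\[
C\cap B'\supseteq C\cap B\neq\emptyset,\qquad
C\setminus B'\supseteq A\setminus B'\ne\emptyset,\qquad
B'\setminus C\supseteq B\setminus C\ne\emptyset .
\]
So $C$ overlaps $B'$. Replacing the path $C,B,A,B'$ by one edge gives a shorter odd cycle, a contradiction.
\end{proof}

Let $\cF$ consist of the complements of the members that contain $r$. By (G2), no three pairwise overlapping members of $\cF$ share a vertex. Farthest mincuts to a fixed source have this property too, which is why each node in the DAG of \cite{BGK22} has at most two parents. Such a family may still contain many pairwise overlapping sets, so it need not be a union of few laminar families. We cover each \emph{set} by two pieces instead.

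\begin{lemma}\label{lem:halves}
Let $\cF$ be a family of subsets of $V$ in which no three pairwise overlapping members share a vertex. Then each $F\in\cF$ can be written as $F^+\cup F^-$ so that both $\{F^+:F\in\cF\}$ and $\{F^-:F\in\cF\}$ are laminar.
\end{lemma}
\begin{proof}
We first orient the overlapping pairs, using a forcing rule like the one for transitive orientations \cite{Gal67}. Consider ordered pairs $(F,H)$ of overlapping members. A \emph{move} replaces one entry by a member that strictly contains it and still overlaps the other entry. Every sequence of moves is finite. Moreover, two moves from the same pair can be continued to a common pair.
\begin{itemize}
\item Suppose they lead to $(F',H)$ and $(F'',H)$. The sets $F',F'',H$ all contain $F\cap H\ne\emptyset$, so $F',F''$ are nested. Thus the two pairs are equal, or one moves to the other. The same holds for two moves of the second entry.
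\item Suppose they lead to $(F',H)$ and $(F,H')$. Then $F'\setminus H'\supseteq F\setminus H'$ and $H'\setminus F'\supseteq H\setminus F'$ are nonempty. So $F'$ overlaps $H'$, and both pairs move to $(F',H')$.
\end{itemize}
By Newman's lemma \cite{New42}, these two properties imply that all maximal sequences of moves from $(F,H)$ end at the same pair $(F^*,H^*)$. Those from $(H,F)$ end at $(H^*,F^*)$. Number the members of $\cF$ arbitrarily, and say that $F$ \emph{beats} $H$ if $F^*$ has a smaller number than $H^*$. Of two overlapping members, exactly one beats the other. By construction,
\begin{equation}\label{eq:force}
\text{if $F\subset F'$ both overlap $H$, then $H$ beats $F$ if and only if $H$ beats $F'$.}
\end{equation}
Define
\[
F^+=F\setminus\bigcup\{H: H\text{ beats }F\},\qquad
F^-=F\setminus\bigcup\{H: F\text{ beats }H\}.
\]
Suppose $v\in F$ lies in neither piece. Then $v\in H\cap H'$, where $H$ beats $F$ and $F$ beats $H'$. Since $F,H,H'$ share $v$, the sets $H,H'$ are nested. This contradicts \eqref{eq:force}. Hence $F=F^+\cup F^-$.

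It remains to compare $F_1^+$ and $F_2^+$ for distinct members $F_1,F_2$. They are disjoint if $F_1,F_2$ are disjoint, or if one beats the other. So let $F_1\subset F_2$. If some $H$ that beats $F_2$ contains $F_1$, they are again disjoint. Otherwise, take any $H$ that beats $F_2$ and meets $F_1$. As $H\not\subseteq F_2$, it overlaps $F_1$, and by \eqref{eq:force} it beats $F_1$. Hence $F_1^+\subseteq F_2^+$. The argument for the sets $F^-$ is symmetric.
\end{proof}

\begin{theorem}\label{thm:guarded}
For a guarded family $\cA$, one can assign $\cO(1)$ words to each vertex $v$, and a \emph{descriptor} of $\cO(1)$ words to each $A\in\cA$, from which $v\in A$ can be decided in $\cO(1)$ time.
\end{theorem}
\begin{proof}
For any laminar family, there is an order of $V$ in which every member is an interval. Take such an order for each of the four families given by Lemmas~\ref{lem:two} and \ref{lem:halves}. A vertex receives its four positions. A member that avoids $r$ is an interval in one of the first two orders. The complement of any other member is the union of an interval in the third order and an interval in the fourth.
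\end{proof}

\section{$\cO(n)$ Space Sensitivity Oracle for All-Pairs Mincuts}\label{sec:oracle}

\subsection{The data structure}
Fix $r\in V$. By Lemmas~\ref{lem:U} and \ref{lem:two}, the members of $\cU$ that avoid $r$ form two laminar families $\cU_1,\cU_2$. We can search these by LCA queries. The members that contain $r$ will be looked up directly, using the following lemma.

\begin{lemma}\label{lem:root}
For each class $S$, all pairs of class $S$ for which the unit of $r$ is stretched give the same unit $R_S$. For each triangle $z$, all pairs for which the block of $r$ is triangular at $z$ give the same unit $R_z$ of $r$.
\end{lemma}
\begin{proof}
Take two such pairs, and let $U,U'$ be their units containing $r$. In the first case, $U$ and $U'$ avoid $S$. In the second, both pairs have the same block of $r$, namely the vertices in the component of $T-z$ containing $r$. Either way, $U$ and $U'$ avoid both pairs. By Lemma~\ref{lem:intact}, each is contained in the other.
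\end{proof}

The sets $R_S$ and $R_z$ are undefined if no such pair exists. When defined they belong to $\cU$, for $R_z$ by Lemma~\ref{lem:types}(2). The data structure has the following components.
\begin{enumerate}
\item For each vertex, its words from Theorem~\ref{thm:guarded} for $\cN$ and for $\cU$.
\item The tree $T$, with a \emph{record} for each edge. The record holds the value of the edge, the descriptors of $N(D)$ for its two sides $D$, and the descriptor of $R_S$ for its class $S$. For each end $z$, it also tells whether $z$ is a triangle and holds the descriptor of $R_z$.
\item The inclusion trees of $\cU_1$ and $\cU_2$, with $V$ added as the root and the singletons as leaves.
\end{enumerate}
We root $T$ and equip all three trees for $\cO(1)$ time LCA queries in linear space \cite{BF00}.

We also need the first and the last lightest edge on a path of $T$. For this we use Cartesian trees \cite{DLW14}. Such a tree has the lightest edge of $T$ at its root, and is built recursively on the two components left by that edge. The lightest edge between two nodes is then their LCA. We keep two Cartesian trees, one breaking ties by smaller depth and one by larger depth. Any path consists of at most two vertical paths, so a query takes $\cO(1)$ time. The total space is $\cO(n)$.

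\subsection{Nearest mincut query}
To decide whether $x\in s^N_t$, find the first lightest edge $e_1$ on the path from $s$ to $t$, and test whether $x\in N(C_1)$. This is correct by Lemma~\ref{lem:types}(1), and it takes $\cO(1)$ time.

\subsection{Separation query}
Let $x\ne y$. We first locate the block $B_i$ of $(s,t)$ that contains $x$. Let $\mu$ be the median of $s,t,x$ in $T$, which is the deepest of their three pairwise LCAs. Then $e_i$ is the last edge of value $c_{s,t}$ on the path from $s$ to $\mu$. Likewise, $e_{i+1}$ is the first such edge on the path from $\mu$ to $t$. One of them is absent if $i=0$ or $i=k$. Their records give $R_S$ and the sets defining $W_i$. They also tell whether $B_i$ is triangular, and give $R_z$ if it is. Algorithm~\ref{alg:sep} completes the query; undefined sets are skipped.

\begin{algorithm}[ht]
\caption{Decide whether some $(s,t)$-mincut separates $x$ from $y$}\label{alg:sep}
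\begin{algorithmic}[1]
\Procedure{Separated}{$s,t,x,y$}
\State $B_i\gets$ the block of $(s,t)$ containing $x$
\State $\mathcal K\gets\{R_S\}$, where $S=S_{s,t}$
\If{$B_i$ is triangular at $z$}
\State add $R_z$ to $\mathcal K$
\ElsIf{$x,y\in W_i$}
\State \textbf{return} False\label{line:core}
\EndIf
\For{$j=1,2$}
\State add to $\mathcal K$ the smallest member of $\cU_j$ containing $x$ and $y$
\EndFor
\If{some set in $\mathcal K$ contains $x,y$ and avoids $s,t$}
\State \textbf{return} False\label{line:unit}
\EndIf
\State \textbf{return} True
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}
Algorithm~\ref{alg:sep} is correct and takes $\cO(1)$ time.
\end{lemma}
\begin{proof}
An answer on Line~\ref{line:core} is correct by Lemma~\ref{lem:types}(1). An answer on Line~\ref{line:unit} is correct by Lemma~\ref{lem:intact}, since $\mathcal K\subseteq\cU$.

Conversely, let $x,y$ lie in one unit $U\subseteq B_i$, and suppose the algorithm does not stop on Line~\ref{line:core}. By Lemma~\ref{lem:types}, $U\in\cU$ and $U$ avoids $s,t$. Moreover, $U$ is stretched unless $B_i$ is triangular. If $r\in U$, then $U$ is $R_S$ or $R_z$, so $U\in\mathcal K$. If $r\notin U$, then $U\in\cU_j$ for some $j$. The smallest member of $\cU_j$ containing $x,y$ is then a subset of $U$, and so it avoids $s,t$. In both cases the algorithm stops on Line~\ref{line:unit}.

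The smallest member of $\cU_j$ containing $x,y$ is their LCA in its inclusion tree. Membership in that set is an ancestor test. All other membership tests use descriptors.
\end{proof}

We have proved the following theorem.

\begin{theorem}\label{thm:queries}
For a connected undirected graph on $n$ vertices with positive edge weights, there is a data structure of $\cO(n)$ words that, given $s,t,x,y\in V$ with $s\ne t$, answers each of the following in $\cO(1)$ worst-case time.
\begin{enumerate}
\item Does some $(s,t)$-mincut separate $x$ from $y$?
\item Does $x$ belong to $s^N_t$?
\end{enumerate}
\end{theorem}

\subsection{Sensitivity queries}
The tree $T$ gives $c_{s,t}$. By Fact~\ref{fact:basic}, one separation query then gives the value after a failure, and four nearest mincut queries give the value after an insertion.

To report a cut we use a \emph{topological order} of the units of $(s,t)$. This is an order $L_0,\dots,L_\ell$ in which the union of every nonempty proper prefix is an $(s,t)$-mincut. It was shown in \cite{BPP26b} that $\cO(n)$ space suffices to produce such an order in $\cO(n)$ time. Appendix~\ref{app:order} derives this from our structure.

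After a failure that lowers the value, output a prefix separating $x$ from $y$. After an insertion that leaves the value unchanged, at least one of $L_0$ and $\ol{L_\ell}$ keeps $x,y$ together, and we output it. In the other cases output $L_0$. This gives our main result.

\begin{theorem}\label{thm:main}
For a connected undirected multigraph on $n$ vertices, there is a sensitivity oracle of $\cO(n)$ words that reports the value of the $(s,t)$-mincut, for any $s\ne t$ and after the failure or insertion of any edge, in $\cO(1)$ worst-case time. It reports a resulting $(s,t)$-mincut in $\cO(n)$ time.
\end{theorem}

\begin{remark}
The space is optimal even for simple graphs (Appendix~\ref{app:prep}). The time to report a cut is optimal in the worst case, since both of its sides may have $\Omega(n)$ vertices.
\end{remark}

\section{Distributed Sensitivity Oracle}\label{sec:labels}

A query for the value uses the words of $s,t,x,y$, a few LCAs, and the records of a few lightest edges. So it suffices to distribute the tree operations, which we do by the usual heavy path method.

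The \emph{summary} of a directed path in $T$ consists of its first and last lightest edges, each with its record and its direction of traversal. A summary takes $\cO(1)$ words. The summary of a reversed path, or of a concatenation of two paths, can be computed from the given summaries.

\begin{lemma}\label{lem:labels}
The nodes of $T$ can be given labels of $\cO(\log n)$ words such that the labels of $u$ and $v$ yield, in $\cO(\log n)$ time, the label and depth of their LCA and the summary of the path from $u$ to $v$.
\end{lemma}
\begin{proof}
Decompose $T$ into heavy paths. Let $\omega(z)$ be one plus the total size of the subtrees of the light children of $z$. For a heavy path $H$, let $\omega(H)=\sum_{z\in H}\omega(z)$. Build a binary search tree on $H$ by taking a weighted median as the root and recursing. A node $z\in H$ has $\cO(1+\log(\omega(H)/\omega(z)))$ ancestors in it.

Suppose the path from the root to $u$ meets the heavy paths $H_1,\dots,H_q$, where $q=\cO(\log n)$. Let $z_j$ be its last node on $H_j$. For each $j$, the label of $u$ stores
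\begin{itemize}
\item the name of $H_j$ and the depth of $z_j$;
\item the summary of the path from $z_j$ to $z_{j-1}$, if $j>1$;
\item for each search tree ancestor $w$ of $z_j$, including $z_j$, the name of $w$ and the summary of the path from $z_j$ to $w$.
\end{itemize}
Since $\omega(H_{j+1})\le\omega(z_j)$, the sizes telescope to $\cO(\log n)$ words.

Given $u$ and $v$, let $H_j$ be their last common heavy path, and let $z_j,z'_j$ be their last nodes on it. Their LCA is the shallower of $z_j,z'_j$, and its label is a prefix of one of the two labels. The search tree LCA $w$ of $z_j$ and $z'_j$ lies between them on $H_j$. So the path from $u$ to $v$ passes through $z_j,w,z'_j$ in order, and it is a concatenation of paths with stored summaries.
\end{proof}

The same construction, without summaries, applies to the inclusion trees of $\cU_1$ and $\cU_2$. Give each vertex its labels in the three trees and its words from Theorem~\ref{thm:guarded}. The labels of $s,t,x$ yield the label of their median $\mu$, and hence the records of $e_i$ and $e_{i+1}$. Ancestor tests reduce to comparing depths of LCAs. So Algorithm~\ref{alg:sep} and the nearest mincut query can be run on the labels alone.

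\begin{theorem}\label{thm:labels}
The vertices of a connected undirected multigraph can be given labels of $\cO(\log n)$ words such that the value of the $(s,t)$-mincut after the failure or insertion of an edge $(x,y)$ can be computed in $\cO(\log n)$ time from the labels of $s,t,x,y$.
\end{theorem}

When $m$ is polynomial in $n$, the labels have $\cO(\log^2n)$ bits. This is optimal. Inserting the edge $(s,t)$ gives the value $c_{s,t}+1$, so any such labels of $s$ and $t$ determine $c_{s,t}$. Labels for edge connectivity need $\Omega(\log^2 n)$ bits \cite{KKKP04}.

\section{Conclusion}
One edge failure or insertion costs nothing asymptotically. The oracle has the space and query time of a Gomory--Hu tree, and the labels have the size of static connectivity labels. Two questions remain.
\begin{enumerate}
\item Our preprocessing is polynomial but not optimized. Can it be made as fast as the construction of a Gomory--Hu tree?
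\item Can an $\cO(n)$ space oracle list all $k$ pairs affected by an update in $\cO(k)$ time?
\end{enumerate}

\begin{thebibliography}{KKKP04}\small
\bibitem[BF00]{BF00} M.~A. Bender and M. Farach-Colton. The LCA problem revisited. In \emph{LATIN}, 2000.
\bibitem[BF04]{BF04} M.~A. Bender and M. Farach-Colton. The level ancestor problem simplified. \emph{Theoret. Comput. Sci.}, 321, 2004.
\bibitem[BGK22]{BGK22} S. Baswana, S. Gupta, and T. Knollmann. Mincut sensitivity data structures for the insertion of an edge. \emph{Algorithmica}, 84, 2022.
\bibitem[Bha25]{Bha25} K. Bhanja. Minimum+1 Steiner cuts and dual edge sensitivity oracle: Bridging the gap between global cut and $(s,t)$-cut. In \emph{ICALP}, 2025. arXiv:2406.15129.
\bibitem[BKP26]{BKP26} K. Bhanja, Y. Kenneth-Mordoch, and A. Petruschka. An optimal structure for all-pairs nearest mincuts and sensitivity oracles for edge insertions. arXiv:2609.31290, 2026.
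\bibitem[BP22]{BP22} S. Baswana and A. Pandey. Sensitivity oracles for all-pairs mincuts. In \emph{SODA}, 2022. arXiv:2011.03291.
\bibitem[BPP26a]{BPP26a} K. Bhanja, M. Parter, and A. Petruschka. Space-optimal sensitivity oracles for single-source mincuts. arXiv:2607.00894, 2026.
\bibitem[BPP26b]{BPP26b} K. Bhanja, M. Parter, and A. Petruschka. Beyond Gomory-Hu: All-pairs $\times$ all-pairs mincuts in $O(n)$ space. arXiv:2611.06478, 2026.
\bibitem[DLW14]{DLW14} E.~D. Demaine, G.~M. Landau, and O. Weimann. On Cartesian trees and range minimum queries. \emph{Algorithmica}, 68, 2014.
\bibitem[DS87]{DS87} P.~F. Dietz and D.~D. Sleator. Two algorithms for maintaining order in a list. In \emph{STOC}, 1987.
\bibitem[DV94]{DV94} Y. Dinitz and A. Vainshtein. The connectivity carcass of a vertex subset in a graph and its incremental maintenance. In \emph{STOC}, 1994.
\bibitem[DV00]{DV00} Y. Dinitz and A. Vainshtein. The general structure of edge-connectivity of a vertex subset in a graph and its incremental maintenance. Odd case. \emph{SIAM J. Comput.}, 30, 2000.
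\bibitem[EG77]{EG77} J. Edmonds and R. Giles. A min-max relation for submodular functions on graphs. \emph{Ann. Discrete Math.}, 1, 1977.
\bibitem[Gal67]{Gal67} T. Gallai. Transitiv orientierbare Graphen. \emph{Acta Math. Acad. Sci. Hungar.}, 18, 1967.
\bibitem[GH61]{GH61} R.~E. Gomory and T.~C. Hu. Multi-terminal network flows. \emph{J. SIAM}, 9, 1961.
\bibitem[GN93]{GN93} D. Gusfield and D. Naor. Extracting maximal information about sets of minimum cuts. \emph{Algorithmica}, 10, 1993.
\bibitem[KKKP04]{KKKP04} M. Katz, N.~A. Katz, A. Korman, and D. Peleg. Labeling schemes for flow and connectivity. \emph{SIAM J. Comput.}, 34, 2004.
\bibitem[New42]{New42} M.~H.~A. Newman. On theories with a combinatorial definition of ``equivalence''. \emph{Ann. of Math.}, 43, 1942.
\bibitem[PQ80]{PQ80} J.-C. Picard and M. Queyranne. On the structure of all minimum cuts in a network and applications. \emph{Math. Programming Stud.}, 13, 1980.
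\end{thebibliography}

\appendix

\section{Reporting a Topological Order of the Units}\label{app:order}

We unfold $T$ outwards from the path between $s$ and $t$. Property \eqref{eq:max} will ensure that each step uncovers at most one new unit.

\subsection*{Additional data}
For each side $D$ of $T$, store a vertex $b(D)\in D\cap S(D)$. For a singleton, put $b(\{v\})=v$. Let $|D|>1$, and let $z$ be the end of the edge of $D$ that lies on the side $D$. The \emph{pieces} of $D$ are the sides facing away from $z$ of the other edges at $z$, together with the singleton of the vertex at $z$, if there is one. They partition $D$, and there are at least two of them.

Let $D^*$ be the piece containing $b(D)$, and put $Z(D)=D\setminus D^*$. Store a pointer to $D^*$. If some edge of $G$ joins $Z(D)$ to $\ol D$, also store the end $w(D)\in\ol D$ of one such edge. All this takes $\cO(n)$ words.

\subsection*{The invariant}
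Fix $s\neq t$. In this appendix, a \emph{mincut} is an $(s,t)$-mincut or a $(t,s)$-mincut. We maintain a partition $\cP$ of $V$ whose \emph{parts} are singletons or sides of $T$ avoiding $s,t$. A mincut \emph{respects} $\cP$ if it splits no part. We also maintain an ordered partition of $V$ into \emph{cells}, each a union of parts, with two properties.
\begin{itemize}
\item[(I1)] The union of every nonempty proper prefix of the cells is an $(s,t)$-mincut.
\item[(I2)] No mincut that respects $\cP$ splits a cell.
\end{itemize}

Initially, the parts are the vertices on the path from $s$ to $t$ and the sides hanging off this path. The cells are the blocks $B_0,\dots,B_k$. Then (I1) is clear. If an $(s,t)$-mincut $X$ respects $\cP$, then $(X\cup C_i)\cap C_{i+1}$ crosses no chosen cut of value at most $c_{s,t}$. By \eqref{eq:max} it equals $C_i$ or $C_{i+1}$, which gives (I2).

A step \emph{opens} a part $D$ with $|D|>1$, that is, it replaces $D$ by its pieces. When all parts are singletons, the cells are the units in topological order.

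Consider one step. Let $\cP'$ be the new partition, let $L$ be the cell containing $D$, and put $Z=Z(D)$. Pick any piece $D'\subseteq Z$.

\begin{lemma}
The following rule preserves (I1) and (I2). If $b(D')$ and $b(D^*)$ share a unit, keep the cells. Otherwise $w(D)$ exists and lies outside $L$. In that case replace $L$ by the two cells $Z,\,L\setminus Z$ if $w(D)$ lies in an earlier cell, and by $L\setminus Z,\,Z$ if it lies in a later cell.
\end{lemma}
\begin{proof}
Let $X$ be a mincut that respects $\cP'$. Complementing it if necessary, assume $b(D)\notin X$. By Lemma~\ref{lem:GH}, $X\setminus D$ is a mincut, and it respects $\cP$. By the same lemma, $D\setminus X$ is a pairwise mincut of value $c(D)$.

Every chosen cut has a side inside a piece of $D$ or inside $\ol D$. As $D\setminus X$ is a union of pieces, it crosses no chosen cut, so it is chosen by \eqref{eq:max}. Hence it is $D$ or a single piece, and that piece must be $D^*$. Thus $X\cap D$ is $\emptyset$ or $Z$. Since $X$ agrees with $X\setminus D$ outside $Z$, it splits neither $Z$, nor $L\setminus Z$, nor any cell other than $L$.

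If $b(D')$ and $b(D^*)$ share a unit, then $X\cap D=\emptyset$ for every such $X$. So $X$ respects $\cP$, and the invariant holds with the old cells.

Otherwise (I2) holds for the new cells, and it remains to check (I1). Take a mincut separating $b(D')$ from $b(D^*)$, and round it at $(P,b(P))$ for every part $P\in\cP'$ with $|P|>1$. This gives a mincut $X$ as above with $X\cap D=Z$. Assume $s\in X$; the case $t\in X$ is symmetric.

We have $c(D^*)=c(D)$, which means $c(Z,D^*)=c(Z,\ol D)$. This value is positive because $G$ is connected, so $w(D)$ exists. By Lemma~\ref{lem:GH}, every edge from $Z$ to $\ol D$ ends in $X_0=X\setminus D$. By (I2), $X_0$ avoids $L$.

Let $Y$ be the union of the cells before $L$. If one of these edges ended in a cell after $L$, it would join $(Y\cup L)\setminus X_0$ to $X_0\setminus(Y\cup L)$. By \eqref{eq:sub}, this is impossible for two $(s,t)$-mincuts. So all these edges end in $Y$. In particular $w(D)\in Y$, and
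\[
c(Y\cup Z)=c(Y)-c(Z,\ol D)+c(Z,D^*)=c(Y).
\]
Thus the one new prefix $Y\cup Z$ is an $(s,t)$-mincut.
\end{proof}

\subsection*{Analysis of the query time}
Each part keeps a pointer to its cell. The cells are kept in a list with constant-time insertions and order comparisons \cite{DS87}. Root each subtree hanging off the path at its point of attachment, and open the parts in breadth-first order.

While the nodes at distance $d$ from the path are being opened, the part containing a vertex $w$ is either $\{w\}$ or the side rooted at its ancestor at distance $d$ or $d+1$ from the path. A level ancestor structure \cite{BF04}, built in $\cO(n)$ time for this query, finds that part in $\cO(1)$ time. So opening $D$ costs one separation query and time proportional to its number of pieces. The total time is $\cO(n)$.

\section{Preprocessing and Space Lower Bound}\label{app:prep}

\paragraph{Preprocessing.}
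The tree $T$ can be built without listing all pairwise mincuts. Process the distinct mincut values $\lambda$ in increasing order. A new cut crosses no chosen cut exactly when, for some node $z$ of the current tree, it splits none of the sides facing away from $z$. So for each $z$, contract these sides. For each pair with $c_{s,t}=\lambda$ that remains distinct, list the $(s,t)$-cuts of value $\lambda$ in the contracted graph until a new one appears. They are the closed sets of a DAG \cite{PQ80}, so they can be listed with polynomial delay, and only $\cO(n)$ of them are already chosen. Add the new cut and repeat. There are $\cO(n)$ additions in total.

Each set $N(D)$ takes one maximum flow computation, and so do the units of each pair. Hence $\cN$ and $\cU$ can be listed in polynomial time. The proofs in Section~\ref{sec:guarded} are polynomial-time constructions, since a sequence of moves has length at most $2n$.

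\paragraph{Space lower bound.}
Let $G$ be a path. Inserting $(x,y)$ raises $c_{s,t}$ exactly when $s$ and $t$ both lie on the subpath from $x$ to $y$. So the answers of an oracle determine the path. There are $n!/2$ paths on $V$, and hence any oracle needs $\Omega(n\log n)$ bits. This is $\Omega(n)$ words of $\Theta(\log n)$ bits.

\end{document}
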